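\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\BC}{\mathrm{BC}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\sg}{{}^{\sigma}\!}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Aut}{Aut}
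\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Theta classes, units, and the motivic action]{Theta classes, units, and the motivic action on the cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prasanna and Venkatesh conjectured that the motivic cohomology of an adjoint motive acts on the rational cohomology of an arithmetic group. Their main theorem checks one numerical consequence of this, conditionally, up to the square root of a rational number. We remove the square root. We also prove the conjecture itself, unconditionally and in every degree, for dihedral forms on inner forms of $\PGL_2$ over any number field, and for a class of endoscopic forms on unitary groups of any rank.
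\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A tempered system of Hecke eigenvalues usually occurs in a whole range of degrees $q,\dots,q+\delta$ of the cohomology of an arithmetic group. In the two extreme degrees, rational classes can often be detected by integration over cycles. In between there are few cycles, and little is known. We shall reach these degrees by means of theta classes, whose rationality comes from the coherent cohomology of abelian varieties.

\subsection{The conjecture}
Let $G$ be a reductive $\Q$-group with no central split torus, and $Y=Y(K)$ an associated arithmetic manifold. Let $\Pi$ be a near-equivalence class of cuspidal representations, with rational Hecke eigenvalues, that are tempered at infinity and contribute to $H^*(Y,\C)$. Prasanna and Venkatesh \cite{PV} define a vector space $\fa_G$ of dimension $\delta$, and make $H^*(Y,\C)_\Pi$ a free module over $\wedge^*\fa_G^*$, generated in degree $q$. The Beilinson regulator maps $H^1_{\mathcal M}((\Ad^*\Pi)_\Z,\Q(1))$ to $\fa_G$. As in \cite[\S5.1]{PV}, we work with its image $L_\Pi$.

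\begin{conj}[{\cite[\S1.2, \S5.4]{PV}}]\label{conj}
The space $L_\Pi$ is a $\Q$-structure on $\fa_G$, and the dual $\Q$-structure $L_\Pi^*\subset\fa_G^*$ preserves $H^*(Y,\Q)_\Pi$.
\end{conj}

The main evidence is \cite[Theorem 7.4.1]{PV}. It concerns $\PGL_{n+1}\times\PGL_n$ and $\SO_{n+1}\times\SO_n$ over an imaginary quadratic field, a harmonic form $\omega$ spanning $H^q(Y,\R)_\Pi$, and the Gross--Prasad cycle $Z$. Put $P=\langle\omega,Z\rangle^2/\langle\omega,\omega\rangle$. The theorem assumes Beilinson's conjectures, the existence of motives, and working hypotheses on periods, among them the Ichino--Ikeda conjecture. Its conclusion is $P\cdot\vol L_\Pi\in\sqrt{\Q}$. For $\PGL_{n+1}\times\PGL_n$ over $\Q$ there are two periods $P^\pm$, and the conclusion is $P^+P^-(\vol L_\Pi)^2\in\sqrt\Q$. The conjecture predicts rational numbers here.

A second result, \cite[Theorem 9.1.1]{PV}, treats all degrees in a case of cubic base change with $\delta=3$. It assumes Beilinson's conjectures and that $\Pi$ accounts for all the cuspidal cohomology, and it holds over $\overline\Q$, up to an undetermined rotation.

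\subsection{Results}

\begin{theorem}\label{thmA}
Under the hypotheses of \cite[Theorem 7.4.1]{PV}, with the archimedean hypothesis normalized as in \S\ref{norm}, the numbers $P\cdot\vol L_\Pi$ and $P^+P^-(\vol L_\Pi)^2$ are rational.
\end{theorem}

This still sees only the top exterior power of $L_\Pi$, and it is empty if a central $L$-value vanishes. Our principal result has neither defect, and assumes no conjectures.

\begin{theorem}\label{thmB}
Conjecture \ref{conj} holds, at every level, in the following cases.
\begin{itemize}
\item[(a)] $F$ is any number field, $G=B^\times/F^\times$ for a quaternion algebra $B$ over $F$, possibly split, and $\Pi$ is dihedral.
\item[(b)] $F$ is totally imaginary, $G=\U(V)$ for a Hermitian space of any dimension over a quadratic extension $E/F$, and $\Pi$ has a nested parameter in the sense of \S\ref{param}.
\end{itemize}
\end{theorem}

The condition in (b) says that the base change of $\Pi$ is a sum of conjugate self-dual Hecke characters, with a restriction on the ordering of their weights. There is no such restriction if $F$ is imaginary quadratic. In both cases the adjoint motive is the one built from Hecke characters, and $L_\Pi$ consists of logarithms of units. If $F$ has $r_2$ complex places, then $\delta=r_2$ in (a) and $\delta=r_2\dim V$ in (b), so $\delta$ is unbounded. Theorem \ref{equiv} gives a version for arbitrary Hecke fields.

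\subsection{Elliptic curves with complex multiplication}
Take an elliptic curve over $\Q$ with complex multiplication by $\Q(\sqrt{-D})$, and a totally imaginary field $F\not\ni\sqrt{-D}$ of degree $2d$. Put $E=F(\sqrt{-D})$. The curve gives a dihedral form $\Pi$ on $\PGL_2$ over $F$. Theorem \ref{thmB}, with Lemma \ref{lattice}, determines each $H^{d+j}(Y,\Q)_\Pi$ from $H^d(Y,\Q)_\Pi$ and the units of $E$ of norm one to $F$. For instance, suppose that $H^d(Y,\Q)_\Pi$ is spanned by one harmonic form $\omega$, and give each hyperbolic factor curvature $-1$. Then \cite[Prediction 1.4.1]{PV} becomes the unconditional statement
\[
\langle\omega,\omega\rangle\in\Q^\times\cdot D^{d/2}\,R_E/R_F,
\]
where $R_E$ and $R_F$ are the regulators. The symmetric powers of the curve give nested parameters of every rank. These occur on the quasi-split unitary groups by automorphic descent \cite{GRS}.

\subsection{The method, and earlier work}
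Let $\dim V'=\dim V-1$. Arithmetic subgroups of $\U(V)\times\U(V')$ act on an abelian variety $A$ with $H_1(A,\Q)=V\otimes V'$, and preserve a line bundle which is nondegenerate but not ample. Restricting its equivariant cohomology to the origin produces classes in group cohomology, compatibly with $\Aut(\C)$. These are theta classes (\S\ref{theta}). Their tempered part is obtained from the lowest degree by applying the top exterior power of the graph of a map $\fa^*_{\U(V')}\to\fa^*_{\U(V)}$ (\S\ref{arch}). The conjecture therefore passes from $\U(V')$ to $\U(V)$, and we can induct from $\U(1)$ (\S\ref{induct}). Theorem \ref{thmA} is proved independently in \S\ref{exact}. There a comparison of two highest weights, in the spirit of Yoshida \cite{Yo}, replaces the case-by-case linear algebra of \cite{PV}.

Periods in the extreme degrees are studied in \cite{BR,GHL,HN}, among other places. Ricoul \cite{Ri} relates certain middle degree periods for $\GL_3$ to adjoint $L$-values, in cases with $\delta=2$. Analogues of the conjecture for coherent cohomology are treated in \cite{Hor,HP}. The closest relative of Theorem \ref{thmB} is the theorem of Darmon, Harris, Rotger and Venkatesh \cite{DHRV}, which uses theta lifts to prove a mod $p$ analogue for dihedral forms of weight one.

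Cohomological theta kernels are due to Kudla and Millson \cite{KM}. Our Schwartz form is a holomorphic variant of the Mathai--Quillen form \cite{MQ}, which is used in \cite{BCG} for a related purpose. Kings and Sprang \cite{KS} obtain algebraic Eisenstein classes from the equivariant coherent cohomology of abelian varieties. K.~Kallal and A.~Venkatesh have announced, in lectures, an algebraic approach to Kudla--Millson series through non-ample line bundles. The idea of \S\ref{rational} should be credited to these sources; we prove what we need of it.

\subsection{Some remaining problems}
We do not prove Conjecture \ref{conj} for representations that do not come from Hecke characters. In particular, the rotation in \cite[Theorem 9.1.1]{PV} is removed only for dihedral forms. Non-nested parameters, and monomial representations of $\GL_n$ with $n\geq3$, also lie outside the method.

\subsection{Notation}
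Numbered references to \cite{PV} are to the 2016 arXiv version. Groups over $F$ are regarded as $\Q$-groups by restriction of scalars. We write $\fp$ for the complexified tangent space of a symmetric space. The group $\Aut(\C)$ acts on $H^*(Y,\C)$ through the coefficients.

In \S\S\ref{units}--\ref{induct}, $E/F$ is a quadratic extension with $E$ totally imaginary, $c$ is its involution, $\eta$ is its quadratic character, and $\Sigma=\Hom(E,\C)$. We let $V$ be a Hermitian space of dimension $n$, and $G=\U(V)$. \emph{If $n\geq3$ we suppose $F$ totally imaginary.} We also suppose $r_2>0$, since otherwise $\delta=0$.

\section{Units and the action of $\fa_G^*$}\label{units}

We first make the conjecture explicit, and state the result that will be proved by induction.

\subsection{Parameters}\label{param}
If the component at $\tau\in\Sigma$ of a Hecke character $\mu$ of $E$ is $(z/\bar z)^a$, we write $a_\tau(\mu)=a$. A \emph{parameter} is a set $\phi=\{\mu_1,\dots,\mu_n\}$ of unitary Hecke characters with $\mu_j|_{\A_F^\times}=\eta^{n-1}$ and
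\[
\{a_\tau(\mu_1),\dots,a_\tau(\mu_n)\}=\{\tfrac{n-1}2,\tfrac{n-3}2,\dots,\tfrac{1-n}2\}\qquad(\tau\in\Sigma).
\]
It is \emph{nested} if it can be numbered so that, for all $k$ and $\tau$, the weight $a_\tau(\mu_k)$ is the largest or the smallest of $a_\tau(\mu_1),\dots,a_\tau(\mu_k)$. This is automatic if $n\le2$. Since $a_{\bar\tau}=a_{\tau c}=-a_\tau$, it is also automatic if $F$ is imaginary quadratic.

An automorphic representation $\pi$ of $G$ has parameter $\phi$ if $\BC(\pi)=\mu_1\boxplus\dots\boxplus\mu_n$. Here and below $\BC(\pi)$ means only the base change of the Satake parameters, at almost all places. Let $H^*_\phi$ be the corresponding generalized Hecke eigenspace in $\varinjlim_KH^*(Y(K),\C)$.

For $\mu\in\phi$ the character $\mu|\cdot|^{(n-1)/2}$ is algebraic. Write its conjugate by $\sigma\in\Aut(\C)$ as $\sg\mu|\cdot|^{(n-1)/2}$. Then $a_{\sigma\tau}(\sg\mu)=a_\tau(\mu)$. Thus $\sg\phi$ is a parameter, nested if $\phi$ is, and $\sigma H^*_\phi=H^*_{\sg\phi}$.

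\subsection{Coordinates}
An embedding $\tau$ above a complex place $v$ of $F$ identifies $G(F_v)$ with $\GL_n(\C)$. Then $\fp=\mathfrak{gl}_n$ is the complexification of the space of Hermitian matrices. In \cite[\S3.1]{PV} we may take $\fa$ to be the diagonal matrices, with coordinates $\epsilon_1,\dots,\epsilon_n$, and $\mathfrak u\cap\fp$ to be the strictly upper triangular matrices $\fn$. The tempered cohomological representation is the irreducible unitary principal series
\[
I_n=\mathrm{Ind}\big((z/\bar z)^{(n-1)/2},\dots,(z/\bar z)^{(1-n)/2}\big).
\]
Its cohomology $\Hom_{\U(n)}(\wedge^*\fp,I_n)$ is free of rank one over $\wedge^*\fa^*$. Let $f_0$ be a generator, and let $\nu$ span $\det\fn$. By \cite[\S3.4.1]{PV},
\begin{equation}\label{action}
(y\cdot f_0)(H\wedge\nu)=\pm\, y(H)\,f_0(\nu)\qquad(y\in\wedge^j\fa^*,\ H\in\wedge^j\fa),
\end{equation}
with a sign depending only on the degrees.

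Put $e_{\tau,a}=\epsilon_i\in\fa_G^*$, where $a=\frac{n+1}2-i$. In \cite[\S\S3.2--3.3]{PV}, $\fa_G^*$ is identified with the Lie algebra of the centralizer of the archimedean parameter. Up to a fixed rational factor, $e_{\tau,a}$ is then the projector onto the line with character $(z/\bar z)^a$. Replacing $\tau$ by $\bar\tau$ or $\tau c$ changes the coordinates on $\fp$ by $Y\mapsto{}^tY$ or $Y\mapsto-{}^tY$. Hence
\[
e_{\bar\tau,-a}=e_{\tau,a}=-e_{\tau c,-a}.
\]

Let $\cU=\{\varepsilon\in\mathcal O_E^\times:\varepsilon\varepsilon^c=1\}\otimes\Q$. By Dirichlet's theorem, each $u$ in the $\Q$-dual $\cU^*$ can be written uniquely as
\[
u(\varepsilon)=\sum_{\tau\in\Sigma}u_\tau\log|\tau\varepsilon|,\qquad u_{\bar\tau}=u_\tau=-u_{\tau c}\in\R.
\]
Note that $u_\tau=0$ above the real places of $F$. For $\mu\in\phi$ put
\[
X_\mu(u)=\sum_\tau u_\tau\,e_{\tau,a_\tau(\mu)}.
\]
The four terms above a complex place of $F$ are equal. As $\mu$ runs over $\phi$ and $u$ over a basis of $\cU^*$, we get a basis of $\fa_G^*$.

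\subsection{The equivariant statement}

\begin{theorem}\label{equiv}
Let $\phi$ be nested. Every automorphic representation with parameter $\phi$ is cuspidal, and is tempered and cohomological at infinity. For $\sigma\in\Aut(\C)$, $\mu\in\phi$, $u\in\cU^*$ and $h\in H^*_\phi$ we have
\[
\sigma\big(X_\mu(u)\cdot h\big)=X_{\sg\mu}(u)\cdot\sigma h.
\]
\end{theorem}

One combination of these operators is easy. The element $z(u)=\sum_{\mu\in\phi}X_\mu(u)$ acts by cup product with $\sum_\tau u_\tau\,d\log|\tau\det|$. This form is pulled back from the arithmetic manifold of $\U(1)$, where its periods are the rational numbers $u(\varepsilon)$. Therefore
\begin{equation}\label{centre}
\sigma(z(u)\cdot h)=z(u)\cdot\sigma h.
\end{equation}
In particular the theorem holds for $n=1$, as in \cite[\S1.3]{PV}.

\subsection{Deduction of Theorem \ref{thmB}}
A parameter defines a homomorphism $W_F\to{}^LG$ whose restriction to $W_E$ is $\mathrm{diag}(\mu_1,\dots,\mu_n)$. We identify the realizations of the adjoint motive with $\widehat\fg$ by means of this homomorphism. If the Hecke eigenvalues are rational, then $\sg\phi=\phi$ for all $\sigma$.

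\begin{lemma}\label{lattice}
Suppose that the Hecke eigenvalues are rational, and give the adjoint motive rational coefficients as in \cite[Definition 4.2.1]{PV}. Then $L_\Pi$ is a $\Q$-structure on $\fa_G$, and
\[
L^*_\Pi=\Big\{\sum_{\mu\in\phi}X_\mu(u_\mu):\ u_\mu\in\cU^*\otimes\overline\Q,\ \ u_{\sg\mu}=\sigma u_\mu\text{ for all }\sigma\Big\}.
\]
\end{lemma}

\begin{proof}
As a representation of $W_F$,
\[
\widehat\fg=\widehat\ft\oplus\bigoplus_{i<j}\mathrm{Ind}_E^F(\mu_i/\mu_j),
\]
where $W_F$ acts on the diagonal matrices $\widehat\ft$ through $\eta$. The induced summands have no Hodge component of type $(0,0)$, so their regulators have target zero. The summand $\widehat\ft$ is an Artin motive. With coefficients in $\overline\Q$, the integral motivic cohomology of its dual is $\cU\otimes\widehat\ft^*$, and the regulator is the logarithm. The dual structure on $\fa_G^*$ is thus the $\overline\Q$-span of the $X_\mu(u)$.

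The rational Betti realization is by definition an inner form of $\widehat\fg$, and the Artin summand is defined over $\Q$. So the descent datum on $\widehat\ft$ is $\sigma$ followed by a permutation $w$ of the coordinates. Its effect on root spaces gives $\mu_{wi}/\mu_{wj}=\sg\mu_i/\sg\mu_j$. The weights of a parameter at $\tau$ are distinct and have sum zero, so $\mu_{wi}=\sg\mu_i$.
\end{proof}

By Theorem \ref{equiv}, an element of $L_\Pi^*$ commutes with $\Aut(\C)$. It therefore preserves rational cohomology, which is Theorem \ref{thmB}(b).

For (a), let $\Pi$ be induced from a character $\mu$ of $E$. The central character is trivial, so $\mu|_{\A_F^\times}=\eta$. Since $\Pi$ is cohomological, $E$ is totally imaginary and $\phi=\{\mu,\mu^{-1}\}$ is a parameter. At a place where $B$ ramifies, the local parameter of $\Pi$ is irreducible, so $E$ does not split there. Hence $E$ embeds in $B$. This makes $B$ a Hermitian plane $V$, and $B^\times/F^\times$ is the adjoint group of $\U(V)$.

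Pulling back to $\U(V)$ carries the $\Pi$-part of cohomology into $H_\phi^*$. It commutes with $\sigma$, and with the action of the space $\fa^*$ of the adjoint group, which is spanned by the $X_\mu(u)-X_{\mu^{-1}}(u)$. A class vanishes if all its adelic translates pull back to zero, because every component of $Y$ has a finite cover by an arithmetic manifold for $\mathrm{SU}(V)$. The identity of Theorem \ref{equiv} therefore holds on $Y$ for these differences. Lemma \ref{lattice} applies equally to the trace zero part of $\widehat\fg$, and (a) follows. \qed

\section{Theta classes and abelian varieties}\label{theta}

Let $n\ge2$, and let $V'$ be a Hermitian space of dimension $m=n-1$. Put $G'=\U(V')$, $W=V\otimes_EV'$ and $N=nm$. We construct classes on the product $Y\times Y'$ of the arithmetic manifolds, and compute their conjugates.

\subsection{The Weil representation}\label{weil}
Call $\Phi\subset\Sigma$ \emph{admissible} if all its conjugates $\sigma\Phi$ are CM types and $\Phi c=\overline\Phi$. Then $\Phi$ is induced from a CM subfield of $E$, and $\sigma\Phi$ is again admissible.

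\begin{lemma}\label{xi}
There is a Hecke character $\xi$ of $E$ with $\xi|_{\A_F^\times}=\eta$ and $a_\tau(\xi)=-\frac12$ for $\tau\in\Phi$.
\end{lemma}

\begin{proof}
Let $\xi_\infty$ be the prescribed archimedean character, and $\xi_0$ any Hecke character extending $\eta$. They agree on $F_\infty^\times$, so $\xi_\infty/\xi_{0,\infty}=\chi_\infty(x/x^c)$ for a character $\chi_\infty$ of $\U(1)(F_\infty)$. If $x$ is a unit, all conjugates of $\prod_{\tau\in\Phi}\tau x/\bar\tau x$ have absolute value one, so $\xi_\infty(x)$ is a root of unity. Thus $\chi_\infty$ kills a subgroup of finite index in the units of norm one. By Chevalley's congruence theorem it extends to an automorphic character $\chi$. Take $\xi=\xi_0\cdot\chi(x/x^c)$.
\end{proof}

The type $\Phi$ gives $W_\R=W\otimes_\Q\R$ a complex structure. For $\lambda\in E^\times$ with $\lambda^c=-\lambda$, the alternating form $\langle x,y\rangle_\lambda=\Tr_{E/\Q}\lambda(x,y)$ has type $(1,1)$, because $\Phi c=\overline\Phi$. The associated Hermitian form has signature $(N,N)$ at each complex place of $F$, where $W_v$ is a sum of two isotropic complex subspaces. At a real place its signature is $(1,1)$, $(2,0)$ or $(0,2)$. Call $\lambda$ \emph{good} if $(0,2)$ does not occur. Equivalently, the total number of negative eigenvalues is
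\[
i=Nr_2+\#\{\text{real places at which $V$ is indefinite}\}.
\]

Let $\mathcal H$ be the Heisenberg group of $\langle\,,\rangle_\lambda$, and $\psi$ the standard character of $\A/\Q$. Let $\omega=\cS\otimes\cS_f$ be the Weil representation of $\mathcal H(\A)\rtimes\U(W)(\A_F)$, split by $\xi$ as in \cite{GR,Ku}. Here $\cS$ is the archimedean part. Let $\theta:\omega\to\C$ be the theta functional. The subspace $W^{0,1}\subset W\otimes_\Q\C$ is an abelian subalgebra of the Heisenberg algebra, so we have the Lie algebra complex
\[
C^\bullet=\cS\otimes\wedge^\bullet(W^{0,1})^*,\qquad C^0=\cS.
\]
It carries an action of $\U(W)(F_\infty)$. Its local factors are as follows.

At a complex place, choose $\tau\in\Phi$ above $v$ and put $X=W\otimes_{E,\tau}\C$. Then $\cS_v$ is the Schwartz space of $X$, with
\[
\omega(g)f(z)=\xi_\tau(\det g)|\det g|^{-1}f(g^{-1}z)=(\det g)^{-1}f(g^{-1}z).
\]
In other words, $\cS_v$ is the space of Schwartz forms of type $(N,0)$. Half of $W_v^{0,1}$ acts by the $\partial/\partial\bar z_j$. The other half acts by linear functions commuting with these, that is, by the $z_j$. So $C_v^\bullet$ is the space of all Schwartz forms on $X$, with type $(p,b)$ placed in degree $N-p+b$. After rescaling, its differential is $\bar\partial+\iota_Z$, where $Z=\sum z_j\,\partial/\partial z_j$.

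At a real place we use the Fock model. It has a variable $x_j$ for each positive direction and $y_j$ for each negative direction, and $W_v^{0,1}$ acts by the $\partial/\partial x_j$ and the $y_j$. For the diagonal torus, $x_j$ has weight $t_j$ and $y_j$ has weight $t_j^{-1}$. With our choice of $\xi$, the weight of the vacuum vector is the product of the $t_j^{-1}$ over the negative directions.

\subsection{A cocycle}
Let $\lambda$ be good, and let $\mathbb D$ be the symmetric space of $\U(W)(F_\infty)$.

\begin{lemma}\label{cocycle}
The double complex of $C^\bullet$-valued forms on $\mathbb D$ contains an invariant cocycle $\Psi$, of total degree $i$, whose restriction to a point of $\mathbb D$ is nonzero in $H^i(C^\bullet)$.
\end{lemma}

\begin{proof}
We take $\Psi=\prod\Psi_v$. Each factor will be detected by a continuous functional that kills coboundaries; the product of these functionals then detects $\Psi$.

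At a complex place, $\mathbb D_v$ is the space of Hermitian metrics $h$ on $X$. On forms on $\mathbb D_v\times X$, the total differential is the derivation $\mathbf d=d_{\mathbb D}+\bar\partial_X+\iota_Z$, and $\mathbf d^2=0$. Put
\[
\beta=\partial_X\,h(z,z),\qquad\Psi_v=\exp(-\mathbf d\beta)=e^{-h(z,z)}\exp\big(-(d_{\mathbb D}+\bar\partial_X)\beta\big).
\]
This is invariant, closed, and Schwartz along $X$. A term with $p$ of the $dz_j$ has degree $p$ in the other differentials, so its total degree is $N$. Evaluation of the $0$-form component at $z=0$ kills coboundaries and takes $\Psi_v$ to $1$.

At a definite real place let $\Psi_v$ be the vacuum. At an indefinite one, the Koszul complex of $(\partial/\partial x,y)$ on $\C[x,y]$ has one-dimensional cohomology, in degree one, detected by a vacuum coefficient. The torus acts trivially on this line, hence so does $\U(1,1)$. Since $\Hom_K(\wedge^j\fp,-)$ is exact, a generator extends to an invariant cocycle $\Psi_v$.
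\end{proof}

Let $\kappa=\prod\kappa_v$ be the component of $\Psi$ with values in $C^0=\cS$, pulled back to the symmetric space of $G\times G'$. It is a closed invariant $i$-form. At a complex place, up to a nonzero constant,
\begin{equation}\label{kappa}
\kappa_v(Y_1,\dots,Y_N)=e^{-|z|^2}\det\big(\overline{Y_1z},\dots,\overline{Y_Nz}\big)
\end{equation}
for Hermitian endomorphisms $Y_k$ of $X$. Indeed, $Y_k$ changes the coefficient of $dz_j$ in $\beta$ by $-2\overline{(Y_kz)_j}$.

For $f\in\cS_f$, applying $\theta$ to the translates of $\kappa\otimes f$ gives a closed $i$-form $\Theta(f)$ on $Y\times Y'$. Let
\[
\cT_\Phi\subset\varinjlim H^i(Y\times Y',\C)
\]
be the span of the classes $\chi(\det g)\chi'(\det g')\Theta(f)$. Here $\lambda$ runs over good elements, $f$ over $\cS_f$, and $\chi,\chi'$ over automorphic characters of $\U(1)$ of finite order. This space does not depend on $\xi$.

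\subsection{Rationality}\label{rational}

\begin{prop}\label{conjtheta}
For $\sigma\in\Aut(\C)$ we have $\sigma\cT_\Phi=\cT_{\sigma\Phi}$.
\end{prop}

\begin{proof}
Let $\Gamma$ run over torsion-free congruence subgroups of $G(F)\times G'(F)$. Let $\cT_\Phi^0\subset\varinjlim H^i(\Gamma,\C)$ be the span of the classes $\theta(\kappa\otimes f)$. By strong approximation, the characteristic function of a component of $Y\times Y'$ is a combination of characters $\chi(\det g)\chi'(\det g')$. Hence a class lies in $\cT_\Phi$ if and only if each of its adelic translates restricts, on the identity component, to an element of $\cT_\Phi^0$. It is enough to show that $\sigma\cT^0_\Phi\subset\cT^0_{\sigma\Phi}$.

We first describe $\cT_\Phi^0$ algebraically. For a lattice $\Lambda\subset W$, the torus $A=W_\R/\Lambda$ is an abelian variety, since $\Phi$ comes from a CM field. Let $\cL$ be a symmetric line bundle on $A$, trivialized at $0$, with Chern class $\langle\,,\rangle_\lambda$ for a good $\lambda$. By the index theorem and Riemann--Roch \cite[\S16]{Mu}, its cohomology lies in degree $i$, and has dimension the absolute value of the Pfaffian on $\Lambda$. A small enough $\Gamma$ acts on $(A,\cL)$, preserving the trivialization. Restriction to the origin gives
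\begin{equation}\label{restrict}
H^i(A,\cL)^\Gamma=H^i_\Gamma(A,\cL)\longrightarrow H^i(\Gamma,\C).
\end{equation}
By GAGA, the equivariant cohomology is the same in the Zariski and analytic topologies. We claim that the images of the maps \eqref{restrict} span $\cT_\Phi^0$.

The functional $\theta$ identifies $\omega$ with the smooth functions on $\mathcal H(\Q)\backslash\mathcal H(\A)$ of central character $\psi$, compatibly with $\U(W)(F)$. We fix the sign of $\psi$ to match the Appell--Humbert description of $\cL$. The smooth sections of $\cL$ are then the functions that transform under $\Lambda\otimes\widehat\Z$ by the semicharacter of $\cL$. They form a subspace $\cS\otimes M$, where $M\subset\cS_f$ also has dimension the absolute value of the Pfaffian. The Dolbeault complex is $C^\bullet\otimes M$, and evaluation at the origin is $\theta$.

Take $\Gamma$ to fix $M$ pointwise. The left side of \eqref{restrict} is computed by $\Gamma$-invariant forms on the symmetric space with values in the Dolbeault complex. By Lemma \ref{cocycle}, $f\mapsto[\Psi\otimes f]$ is an injection $M\to H^i(A,\cL)^\Gamma$. By dimension it is a bijection. The image of $[\Psi\otimes f]$ under \eqref{restrict} is $\theta(\kappa\otimes f)$. Every $f\in\cS_f$ belongs to some $M$, so the claim follows.

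Now conjugate $A$, $\cL$ and the action of $\Gamma$ by $\sigma$. Since \eqref{restrict} is algebraic, $\sigma$ carries its image for $(A,\cL)$ to its image for $(A^\sigma,\cL^\sigma)$. The simple algebra $\End_E(W)$ acts on $A^\sigma$ up to isogeny. We may therefore identify $H_1(A^\sigma,\Q)$ with $W$ as a module over this algebra, and in particular as a $\Gamma$-module. The complex structure is now that of $\sigma\Phi$.

For $a\in\End_E(W)$ with Hermitian adjoint $a^\dagger$, the isogeny $\varphi_\cL:A\to A^\vee$ satisfies $a^\vee\varphi_\cL=\varphi_\cL a^\dagger$. This relation survives conjugation. Hence the Chern class of $\cL^\sigma$ is $\langle bx,y\rangle_\lambda$, where $b$ commutes with $\End_E(W)$. So $b\in E^\times$, and $b\in F^\times$ because the form is alternating. Finally, $\cL^\sigma$ is symmetric and has its cohomology in degree $i$, so $b\lambda$ is good. The claim, applied to $\sigma\Phi$, completes the proof.
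\end{proof}

\section{The archimedean computation}\label{arch}

We now find the tempered part of $\kappa$. We use archimedean Howe duality \cite{Howe}: an irreducible $\pi_v\boxtimes\pi_v'$ is a quotient of $\cS_v$ in at most one way up to scalars, and if it is a quotient then each factor determines the other. A prime refers to $G'$.

\subsection{Complex places}

\begin{prop}\label{local}
Let $\tau\in\Phi$ lie above a complex place $v$. There is a nonzero intertwining map $T:\cS_v\to I_n\boxtimes I_m$, and
\[
T\kappa_v=\Big(\bigwedge_{j=1}^m(\epsilon_j+\epsilon'_j)\Big)\cdot f_0,
\]
where $f_0$ is a nonzero class of lowest degree for $I_n\boxtimes I_m$.
\end{prop}

\begin{proof}
Identify $X$ with the $n\times m$ matrices, on which $(g,g')$ acts by $z\mapsto gz\,{}^tg'$. Let $X_0$ be the subspace where $z_{jk}=0$ for $j>k$, and put
\[
\ell(f)=\int_{X_0}f(z)\prod_{j=1}^m(z_{jj}/\bar z_{jj})^{n-j}\,dz.
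\]
Let $b$ be upper triangular and $b'$ lower triangular, with diagonal entries $t_j$ and $t'_j$. The pair $(b,b')$ preserves $X_0$, with Jacobian $\prod_{j\le m}|t_j|^{2(n-j)}|t'_j|^{2j}$. Its determinant on $X$ is $(\det b)^m(\det b')^n$. Therefore
\[
\ell(\omega(b,b')f)=\prod_{j=1}^nt_j^{\,n+1-2j}\prod_{j=1}^m\overline{t'_j}^{\;2j-m-1}\cdot\ell(f).
\]
This character is the square root of the modulus character, multiplied by the unitary characters defining $I_n$ and $I_m$. So $Tf(g,g')=\ell(\omega(g,g')f)$ defines a map to $I_n\boxtimes I_m$.

Since $N=\dim\fn+\dim\fn'+m$, we have $T\kappa_v=y\cdot f_0$ for some $y\in\wedge^m(\fa\oplus\fa')^*$. We find $y$ from \eqref{action}. Extend \eqref{kappa} complex linearly. The vector attached to $(Y,Y')\in\fp\oplus\fp'$ is then ${}^tY\bar z+\bar zY'$. For $z\in X_0$ we need the determinant of the vectors
\[
E_{kj}\bar z\ \ (j<k\le n),\qquad\bar zE_{jk}\ \ (j<k\le m),\qquad H_l\bar z+\bar zH'_l\ \ (1\le l\le m),
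\]
where the $E_{jk}$ are matrix units and $(H_l,H'_l)\in\fa\oplus\fa'$.

Generically $\bar z=tu$, with $t$ a diagonal $n\times m$ matrix and $u$ upper unipotent. Multiply all the vectors on the right by $u^{-1}$. Conjugation by $u$ has determinant one on $\fn'$, and fixes $H_l'$ modulo $\fn'$. The determinant is thus the same as for $\bar z=t$. In that case the first two families are $\bar z_{jj}E_{kj}$ and $\bar z_{jj}E_{jk}$, and the third is diagonal. The determinant is
\[
\pm\prod_{j=1}^m\bar z_{jj}^{\,2(n-j)}\cdot\det\big(\epsilon_j(H_l)+\epsilon'_j(H'_l)\big)_{j,l\le m}.
\]
So $\ell(\kappa_v(H\wedge\nu\wedge\nu'))$ is the value of $\bigwedge(\epsilon_j+\epsilon_j')$ on $H=\bigwedge(H_l,H'_l)$, multiplied by
\[
\pm\int_{X_0}e^{-|z|^2}\prod_j|z_{jj}|^{2(n-j)}dz\neq0.
\]
By \eqref{action}, $y$ is a nonzero multiple of $\bigwedge(\epsilon_j+\epsilon'_j)$.
\end{proof}

\subsection{Real places}\label{real}
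Here $n=2$, and only the trivial character of $G'(F_v)=\U(1)$ will occur. The weights in \S\ref{weil} give the $\U(1)$-invariants of the Fock space. In signature $(0,2)$ there are none. In signature $(2,0)$ they are spanned by the vacuum $\kappa_v$. In signature $(1,1)$ they are spanned by the $x^{k+1}y^k$, and form an irreducible discrete series of weight two.

In the last case $\kappa_v$ takes values in these invariants. It is nonzero, since otherwise $\Psi_v$ would be an invariant vector of $C_v^1$, whereas $\cS_v$ has no finite-dimensional subrepresentation. So for good $\lambda$, the image of $\kappa_v$ is in both cases a nonzero cohomology class of a discrete series representation.

\section{Proof of Theorem \ref{equiv}}\label{induct}

\subsection{Descent}
For the moment let $\xi$ be any unitary Hecke character extending $\eta$. Say that cuspidal representations $\pi$ of $G$ and $\pi'$ of $G'$ are \emph{paired} if the theta functions have nonzero projection to $\pi\boxtimes\pi'$. The unramified theta correspondence then gives
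\begin{equation}\label{satake}
\BC(\pi)=\BC(\pi')\,\xi^{-1}\boxplus\xi^{n-1}.
\end{equation}

\begin{lemma}\label{descent}
Let $\pi$ be cuspidal, with almost all Satake parameters of absolute value one. Suppose that $L^S(s,\pi\times\xi^{1-n})$ has a pole at $s=1$. Then $\pi$ is paired with a cuspidal $\pi'$, for some $\lambda$ and some $V'$ of dimension $n-1$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 3.1]{JW}, as corrected in \cite{Wu}; see also \cite{Ya}. It holds for any quadratic extension of number fields. Suppose that $\chi|_{\A_F^\times}=\eta^{n-1}$, and that $L^S(s,\pi\times\chi^{-1})$ has a pole at $s=1$ and none to its right. The theorem says that $\pi$ then has a nonzero theta lift, relative to $\chi$, to a space of dimension $n-k$ for some odd $k\geq1$.

This applies to $\chi=\xi^{n-1}$, because the Euler product converges for $\mathrm{Re}\,s>1$. If $k\ge3$ were possible, $\BC(\pi)$ would contain $\chi|\cdot|^{(k-1)/2}$, which is not unitary. So $k=1$, and the lift is a first occurrence. It is cuspidal by the tower property.
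\end{proof}

\begin{lemma}\label{cusp}
No cuspidal datum on a proper Levi subgroup of $G$ gives rise to the Hecke eigenvalues of a parameter $\phi$.
\end{lemma}

\begin{proof}
Such a datum consists of cuspidal representations $\rho_l$ of general linear groups over $E$, and a cuspidal $\pi_0$ on a unitary group in $n_0<n$ variables. We would have
\[
\mu_1\boxplus\dots\boxplus\mu_n=\BC(\pi_0)\boxplus\mathop{\boxplus}_l\big(\rho_l\boxplus(\rho_l^c)^\vee\big).
\]
All Satake parameters have absolute value one, so the $\rho_l$ are unitary. The ratios $\mu_i/\mu_j$, for $i\ne j$, have infinite order. By Hecke's equidistribution theorem, the $\mu_j$ take distinct values at infinitely many primes. Hence no $\rho_l$ equals a $\mu_j$, since $\mu_j$ would then occur twice.

It follows that the factors of $\prod_iL^S(s,\mu_i/\mu_j)$ coming from the $\rho_l$ are holomorphic at $s=1$. So $L^S(s,\pi_0\times\mu_j^{-1})$ has a pole there, for every $j\le n$.

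After twisting by a character of the determinant, Lemma \ref{descent} and \eqref{satake} split off $\mu_1$ from $\BC(\pi_0)$. What remains is a twist of the base change of a cusp form in $n_0-1$ variables, and it retains the poles for $j>1$. Repeating this gives $\BC(\pi_0)=\mu_1\boxplus\dots\boxplus\mu_{n_0}$. But then there is no pole for $j=n$.
\end{proof}

By Franke's theorem \cite{Fr}, cohomology is computed by automorphic forms. So Lemma \ref{cusp} shows that $H_\phi^*$ is the $(\fg,K)$-cohomology of the cusp forms with parameter $\phi$.

\subsection{The induction}
Let $\phi$ be nested, with $n\geq2$, and assume Theorem \ref{equiv} in dimension $n-1$. Put $\Phi=\{\tau:a_\tau(\mu_n)<0\}$. The same recipe applied to $\sg\mu_n$ gives $\sigma\Phi$, so $\Phi$ is admissible. Choose $\xi$ by Lemma \ref{xi}.

Nesting gives $a_\tau(\mu_n)=\frac{1-n}2$ on $\Phi$. Hence $\mu_n\xi^{1-n}=\chi(x/x^c)$ for a character $\chi$ of finite order. Multiplication by the locally constant function $\chi\circ\det$ commutes with $\fa_G^*$, and $\sigma$ turns it into multiplication by $\sigma\circ\chi\circ\det$. We may therefore suppose that $\mu_n=\xi^{n-1}$. Then
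\[
\phi'=\{\mu_1\xi,\dots,\mu_{n-1}\xi\}
\]
is a nested parameter in dimension $n-1$.

Any $\pi$ with parameter $\phi$ is cuspidal, and is paired with some $\pi'$ with parameter $\phi'$. By induction $\pi'_v=I_m$ at complex places, and $\pi'_v$ is trivial at real places. By Howe duality and \S\ref{arch}, the element $\lambda$ is good, and $\pi_\infty$ is tempered and cohomological. This proves the first assertion of the theorem for all nested parameters in dimension $n$, including $\sg\phi$.

Define $J_\Phi:\fa_{G'}^*\to\fa_G^*$ by $e'_{\tau,a}\mapsto e_{\tau,a+1/2}$ for $\tau\in\Phi$. Let $x_1,\dots,x_k$ be the basis of $\fa^*_{G'}$ formed by the $X_{\mu_j\xi}(u)$, with $j<n$ and $u$ in a basis of $\cU^*$. Let $y_1,\dots,y_k$ be the corresponding elements $X_{\mu_j}(u)$. A superscript $\sigma$ will mean that the characters are replaced by their conjugates. Comparing weights, we see that
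\[
y_l=J_\Phi x_l,\qquad y_l^\sigma=J_{\sigma\Phi}x_l^\sigma.
\]

Fix $V'$, a good $\lambda$, and $f\in\cS_f$. Let $t$ be the component of $[\Theta(f)]$ in $H_\phi^*\otimes H^*_{\phi'}$. It is determined by its pairings with cuspidal harmonic forms, which decrease rapidly \cite{Bo}. So it is represented by the projection of $\Theta(f)$ to the cusp forms with parameters $(\phi,\phi')$.

On each irreducible summand, that projection factors at infinity through the unique intertwining map. The product over $v$ of the elements in Proposition \ref{local} spans the top exterior power of the graph of $J_\Phi$. Thus
\begin{equation}\label{t}
t=\prod_l(x_l+y_l)\cdot\sum_pb_p\otimes b'_p,
\end{equation}
where $(b'_p)$ is a basis of $H^{q'}_{\phi'}$, and the $b_p\in H^q_\phi$ are almost all zero.

The same reasoning applies to every class in $\cT_{\sigma\Phi}$, because characters of $\U(1)$ of finite order are trivial at infinity. Proposition \ref{conjtheta} therefore gives
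\begin{equation}\label{st}
\sigma t=\prod_l(x_l^\sigma+y_l^\sigma)\cdot\sum_p\tilde b_p\otimes\sigma b'_p,\qquad\tilde b_p\in H^q_{\sg\phi}.
\end{equation}
For $I\subset\{1,\dots,k\}$, write $x_I$ and $y_I$ for the corresponding monomials. By induction $\sigma(x_Ib'_p)=x_I^\sigma\,\sigma b'_p$, and these elements form a basis of $H^*_{\sg\phi'}$. Apply $\sigma$ to \eqref{t} and compare coefficients with \eqref{st}. The signs in the two expansions agree, and we get $\sigma(y_Ib_p)=y_I^\sigma\tilde b_p$. The case $I=\emptyset$ gives $\tilde b_p=\sigma b_p$. Hence
\begin{equation}\label{key}
\sigma(y_I\,b)=y_I^\sigma\,\sigma b
\end{equation}
for all $I$, and for all $b$ in the span $\mathcal P$ of the $b_p$, as $V'$, $\lambda$ and $f$ vary.

We claim that $\mathcal P=H_\phi^q$. The space $\mathcal P$ is stable under $G(\A_f)$. It is the sum of its intersections with the isotypic parts for the various $\pi_\infty$, because $(V',\lambda)$ determines $\pi_\infty$. If $\mathcal P$ were a proper subspace, it would thus be orthogonal to the degree $q$ cohomology of some irreducible space of cusp forms $\pi$ with parameter $\phi$. But $\pi$ is paired with some $\pi'$. The projection $\omega\to\pi\boxtimes\pi'$ is then the tensor product of two nonzero maps, at the infinite and the finite places. By \S\ref{arch} the first does not kill $\kappa$. So for some $f$ the class $t$ has a nonzero component in $\pi\boxtimes\pi'$, a contradiction.

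The $y_l$ and the $z(u)$ span $\fa_G^*$, and $H_\phi^*$ is generated by $H^q_\phi$. The theorem now follows from \eqref{key} and \eqref{centre}. \qed

\section{The period theorem without square roots}\label{exact}

In this section we prove Theorem \ref{thmA}. As in \cite{PV}, Beilinson's conjectures are taken to include Deligne's conjecture with coefficients \cite{De}.

\subsection{Normalizations}\label{norm}
Write $a\approx b$ if $a/b\in\Q^\times\pi^{\Z/2}$. It is enough to show that the numbers in Theorem \ref{thmA} are zero or $\approx1$. Indeed their squares are rational by \cite[Theorem 7.4.1]{PV}, and $\pi$ is transcendental. We suppose them nonzero.

Until \S\ref{end}, let $H\subset G$ be one of the pairs of \cite[\S6.2]{PV} over $F=\Q(\sqrt{-D})$. Let $T$ be a maximal torus of the complex group $G\otimes_F\C$, and let $r$ be its rank. The degree $q$ is both the number of positive roots and the dimension of $H$ over $F$. Let $\Delta_G\in F^\times$ be the discriminant of the even-dimensional quadratic space occurring in $G$, or $1$ if there is none. Define $\Delta_H$ likewise. The absolute values $|\Delta_G|$ and $|\Delta_H|$ lie in $\sqrt\Q$, and are well defined modulo $\Q^\times$.

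Hypothesis (iv) of \cite[\S6.7]{PV} concerns an integral over $H(\C)$. We read it as a purely archimedean statement: the integral is a rational multiple of the expected ratio of $L$-factors, when the Haar measure comes from a Chevalley basis and Lebesgue measure on $\C$. An $F$-rational volume form is $\sqrt{\Delta_H}$ times a Chevalley form, up to $F^\times$. So the local Tamagawa measure differs from ours by $D^{q/2}|\Delta_H|$, up to $\Q^\times$. For split $H$ this is exactly the hypothesis printed in \cite{PV}. In general it differs by $|\Delta_H|$, which is invisible modulo $\sqrt\Q$.

\subsection{The automorphic side}
With this normalization, \cite[Theorem 6.8.1]{PV} reads
\[
P\approx\Big|\frac{\disc\fg}{\disc\mathfrak k}\Big|^{1/2}D^{q/2}|\Delta_H|\,\frac{L(\frac12,\rho)}{L(1,\Ad)}.
\]
Here $L(s,\rho)$ is the Rankin--Selberg $L$-function, squared in the $\PGL$ case. The discriminants are taken for $\Tr_{F/\Q}b$, where $b$ is the trace form, on a $\Q$-basis of $\fg$ and on a compact Chevalley basis of $\mathfrak k$.

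The determinant of $b$ lies in $\Delta_G\Q^\times F^{\times2}$, and $\dim_F\fg=r+2q$. So $|\disc\fg|^{1/2}\approx D^{r/2}|\Delta_G|$. Each root plane of $\mathfrak k$ contributes a square. So $|\disc\mathfrak k|^{1/2}\approx\gamma$, where $\gamma$ is the covolume of $X_*(T)$ for the form $2b$.

Let $\Reg$ be the absolute value of the determinant of a basis of $L_\Pi\subset\fa_G=X_*(T)\otimes\C$ against a basis of $X_*(T)$. Then $\vol L_\Pi=\gamma\Reg$. We obtain
\begin{equation}\label{aut}
P\cdot\vol L_\Pi\approx D^{(r+q)/2}\,|\Delta_G\Delta_H|\,L(\tfrac12,\rho)\,\frac{\Reg}{L(1,\Ad)}.
\end{equation}

\subsection{The adjoint motive}
Let $M$ be the adjoint motive over $F$, with the weak polarization $Q$ given by the trace form. We use $Q$ to identify $M$ with its dual, and extend it to exterior powers. Fix $F\subset\C$, and let a bar denote conjugation of the coefficients in Betti cohomology. Put
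\[
h=Q(v,\bar v)\in\R^\times/\Q^\times,\qquad v\text{ a generator of }\det\nolimits_F\Fil^1H_{\rm dR}(M).
\]

\begin{lemma}\label{adj}
Beilinson's conjecture gives $\Reg\approx L(1,\Ad)\,D^{(r+q)/2}|\Delta_G|\,h^{-1}$.
\end{lemma}

\begin{proof}
Write $H_{\rm B}(M)\otimes\C=\fn^+\oplus\ft\oplus\fn^-$, according to the sign of the Hodge degree. The Deligne cohomology is
\[
(\ft\oplus\fn^-)/2\pi iH_{\rm B}(M)_\R\simeq\ft_\R,
\]
where $\ft_\R$ is the real Betti form of $\ft$. The conjecture at $s=1$ says that $\det L_\Pi$ is $L(1,\Ad)$ times the ratio of the determinants of two $\Q$-structures, namely $H_{\rm dR}/\Fil^1$ and $2\pi iH_{\rm B}$. We compute with the measures defined by $Q$. Let $\beta\in\sqrt\Q$ be the covolume of $X_*(\widehat T)$.

The covolume of $L_\Pi$ is $\approx\beta\Reg$. The covolume of $H_{\rm B}$ is $\approx\beta$: an inner form of $\widehat\fg$ has the discriminant of the split form, and root planes contribute squares up to sign.

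The measures induced on $\ft=\ft_\R\oplus i\ft_\R$ and on $\fn^-$ are, up to $\Q^\times$, those of the Hermitian form $Q(x,\bar y)$. For such a measure, the $F$-span of a basis $z_1,\dots,z_k$ has covolume $D^{k/2}|\det Q(z_j,\bar z_l)|$. For $H_{\rm dR}/\Fil^0$, which is dual to $\Fil^1$, this is $\approx D^{q/2}h^{-1}$.

For $\Fil^0/\Fil^1$ we have $|\det Q(z_j,\bar z_l)|=|\det Q(z_j,z_l)|$. Up to sign and squares in $F$, the last determinant is that of $Q$ on $H_{\rm dR}(M)$. Since $\det M$ is the quadratic Artin motive of $F(\sqrt{\Delta_G})$, it lies in $\Delta_G\Q^\times F^{\times2}$. So this covolume is $\approx D^{r/2}|\Delta_G|$. Altogether
\[
\beta\Reg\approx L(1,\Ad)\cdot D^{(r+q)/2}|\Delta_G|\,h^{-1}\cdot\beta^{-1},
\]
and $\beta^2$ is rational.
\end{proof}

\subsection{The Rankin--Selberg motive}

\begin{lemma}\label{rs}
Deligne's conjecture gives $L(\frac12,\rho)\approx|\Delta_H|\,h$, if this value is nonzero.
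\end{lemma}

\begin{proof}
Choose a number field $k$ of coefficients for the $\widehat G$-motive of $\Pi$. Let $R$ be the tensor product of the two standard representations, twisted to weight $-1$. In the $\PGL$ case add its dual, twisted to the same weight. We use the same letter for the resulting motive over $F$. It has a symplectic form $Q_R$, and its rank is $2e$ with $e$ even. We have $L(\frac12,\rho)=L(0,R)$; in the $\PGL$ case this uses that $\Pi$, having rational Hecke eigenvalues, is self-dual.

Let $w_1,\dots,w_e$ be an $F\otimes k$-basis of $\Fil^0H_{\rm dR}(R)$, and put $w=\bigwedge w_j$. The Deligne period of $\mathrm{Res}_{F/\Q}R$ is the determinant of
\[
H_{\rm B}(R)\otimes\C\longrightarrow(H_{\rm dR}(R)/\Fil^0)\otimes_\Q\C.
\]
Splitting the target according to the two embeddings of $F$ introduces the factor $(2\sqrt{-D})^e$, which is rational. Up to factors $\pm2\pi i$, the $2e$ coordinates of the map are then $Q_R(\cdot,w_j)$ and $Q_R(\cdot,\bar w_j)$. As $\Fil^0$ is Lagrangian, the period is $Q_R(w,\bar w)$, up to $k^\times$ and a power of $\pi$.

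We compare $w$ with $v$. Let $R^+$ be the sum of the weight spaces on which the half sum of the positive coroots of $\widehat G$ is positive. The line $\det R^+$ is stable under the Borel subgroup. We claim that its weight is the sum of the positive roots, which is the weight of $\det\widehat\fn$.

For $\mathrm{SL}_n\times\mathrm{SL}_{n+1}$, the weight $e_i+f_j$ is positive exactly when $i+j\le n+1$. These weights add up to half the sum of the positive roots, and the dual contributes the other half.

For $\SO_{2l}\times\mathrm{Sp}_{2n}$, with $l\in\{n,n+1\}$, the cocharacter takes the value $l-i$ on $e_i$ and $n-j+\frac12$ on $f_j$. The two positive weights among $\pm e_i\pm f_j$ add up to $2e_i$ or $2f_j$, according to which value is larger. The total is $\sum2(l-i)e_i+\sum2(n+1-j)f_j$, as claimed.

In this case the reflection giving the pinned outer automorphism acts by $(-1)^n$ on $\det R^+$, and by $(-1)^{l-1}$ on $\det\widehat\fn$. The signs differ exactly when $l=n$, that is, when $H$ is even orthogonal.

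The two lines thus generate subrepresentations of $\wedge^eR$ and $\wedge^q\widehat\fg$ that are irreducible and isomorphic under $\widehat G$. The corresponding motives differ by a Tate twist and by the quadratic character of $F(\sqrt{\Delta_H})$. The last steps of their Hodge filtrations are spanned by $w$ and $v$. By Schur's lemma, their bilinear forms are proportional over $k$. The two twists multiply a de Rham generator by a power of $2\pi i$ and by $\sqrt{\Delta_H}$. Hence $Q_R(w,\bar w)\in k^\times\pi^\Z|\Delta_H|\,h$.

Deligne's conjecture now says that $L(\frac12,\rho)/(\pi^j|\Delta_H|h)$ lies in $k\subset k\otimes\C$, for some integer $j$. It also lies in $1\otimes\C$, so it is rational.
\end{proof}

\subsection{End of the proof}\label{end}
Substituting Lemmas \ref{adj} and \ref{rs} in \eqref{aut}, we find
\[
P\cdot\vol L_\Pi\approx D^{r+q}\,|\Delta_G|^2|\Delta_H|^2\approx1.
\]

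There remains $\PGL_{n+1}\times\PGL_n$ over $\Q$. One of the two cycles is twisted by an odd quadratic character \cite[\S7.1.2]{PV}; let $F$ be the imaginary quadratic field that it defines. Apply \cite[Theorem 6.8.1]{PV} to $\Pi$ and to its twist. The square root in that theorem occurs twice, so
\[
P^+P^-\approx L(0,R_F)/L(1,\Ad)^2,
\]
where $R_F$ is the base change of $R$ to $F$. The proof of Lemma \ref{rs} applies to $R_F$, and gives $L(0,R_F)\approx h$. On the other hand, $h$ is the square of the volume of $\Fil^1H_{\rm dR}(\Ad\Pi)$, up to $\Q^\times$. Squaring the formula of \cite[Lemma 2.2.2]{PV} and using the functional equation gives $(\vol L_\Pi)^2\approx L(1,\Ad)^2/h$. Hence $P^+P^-(\vol L_\Pi)^2\approx1$. \qed

\end{document}
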